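\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{algorithm}
\usepackage{algorithmic}
\usepackage{booktabs}
\usepackage{enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Problem}

\newcommand{\defn}[1]{\textbf{\emph{#1}}}
\newcommand{\miss}{\operatorname{miss}}
\newcommand{\la}{\operatorname{la}}
\newcommand{\load}{\operatorname{load}}

\title{Directed Linear Arboricity with $\Delta+O(\log\Delta)$ Forests}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper shows that every digraph with in-degrees and out-degrees at most $\Delta$ decomposes into $\Delta+O(\log\Delta)$ directed linear forests, and that such a decomposition can be found in expected polynomial time. The Directed Linear Arboricity Conjecture of Nakayama and P\'eroche predicts $\Delta+1$, and the best previous bound, due to Shi and Hu~\cite{shihu}, is $\Delta+O(\sqrt{\Delta}\log^4\Delta)$. Our error term is thus exponentially smaller, and it does not depend on the number of vertices. The proof builds on an idea that Fineman and Mohammadi~\cite{fm} introduced for parallel edge coloring: flipping alternating paths at random spreads out the missing colors. We use the spread-out missing colors to open monochromatic cycles. To analyze the process, we prove a version of the algorithmic local lemma in which the region affected by a step may depend on the current coloring.
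\end{abstract}

\section{Introduction}
Throughout, a digraph $D$ is finite and has no loops or parallel arcs; two opposite arcs are allowed. Its \defn{maximum degree} $\Delta$ is the largest in-degree or out-degree of a vertex. A \defn{directed linear forest} is a union of vertex-disjoint directed paths, and the \defn{linear arboricity} $\la(D)$ is the least number of directed linear forests that partition the arcs of $D$. If $D$ is \defn{$\Delta$-regular}, meaning that all in-degrees and out-degrees equal $\Delta$, then counting arcs gives $\la(D)\ge\Delta+1$. In 1987, Nakayama and P\'eroche~\cite{np} conjectured that $\Delta+1$ forests always suffice. The complete digraphs on three and five vertices are exceptions, and they are conjectured to be the only ones~\cite{hlbs}. This is the directed form of the Linear Arboricity Conjecture of Akiyama, Exoo, and Harary~\cite{aeh}, which states that a graph of maximum degree $\Delta$ decomposes into $\lceil(\Delta+1)/2\rceil$ linear forests.

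\begin{problem}[Directed linear arboricity]\label{prob:la}
Given a digraph $D$ of maximum degree $\Delta$, partition its arcs into $\Delta+k$ directed linear forests, with the error term $k$ as small as possible.
\end{problem}

Alon~\cite{alon,as} showed that $k=o(\Delta)$ is possible. Later work reduced the error to $O(\sqrt\Delta\log^4\Delta)$, first for graphs~\cite{lp} and then for digraphs~\cite{shihu}. These proofs use random partitions or the nibble, in which degrees fluctuate by about $\sqrt\Delta$. Christoph et al.~\cite{rotations} recently passed this barrier for undirected graphs whose number of vertices $n$ is not too large, obtaining error $O(\log n)$. As they point out in~\cite{cyclefactors}, their method neither applies to digraphs nor gives an efficient algorithm.

Our starting point is an algorithm for a different problem. To speed up parallel $(\Delta+1)$-edge coloring, Fineman and Mohammadi~\cite{fm} pair up the colors and flip alternating paths independently with probability $1/2$. Since a path has only two ends, the color missing at a vertex shares its coin with at most one other vertex. The missing colors therefore spread out, whatever the initial coloring was. What matters to us is that this randomization never uncolors an edge, so it has no $\sqrt\Delta$ loss.

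\paragraph{Cycle reduction.}
A partial coloring of the arcs is \defn{proper} if no two arcs of the same color share a head or share a tail. Each color class then consists of vertex-disjoint directed paths and cycles, and only the cycles stand in our way. For a proper partial coloring $\chi$ with palette $[q]=\{1,\dots,q\}$, define the \defn{load} of a vertex $w$ by
\[
\load_\chi(w):=\sum_{C}\frac1{|C|},
\]
where $C$ ranges over the monochromatic directed cycles through $w$ of length $|C|\le q$. If all loads are small, then one can delete an arc from every monochromatic cycle so that the deleted arcs form a digraph of small degree. The main task is therefore the following.

\begin{problem}[Cycle reduction]\label{prob:cycle}
Given a $\Delta$-regular digraph, find a proper partial coloring with $\Delta+O(\log\Delta)$ colors in which every vertex has load $O(\log\Delta)$ and meets $O(\log\Delta)$ uncolored arcs.
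\end{problem}

\subsection*{Results}

\begin{theorem}[Cycle reduction]\label{thm:cycle}
Let $\Delta$ be sufficiently large and let $r:=\lceil30\log_2\Delta\rceil$. Every $\Delta$-regular digraph has a proper partial coloring with $\Delta+200r$ colors in which every vertex has load less than $1000r$ and meets fewer than $2r$ uncolored arcs. A randomized algorithm finds one in expected polynomial time.
\end{theorem}

\begin{theorem}[Directed linear arboricity]\label{thm:main}
There is an absolute constant $C$ such that every digraph $D$ of maximum degree $\Delta\ge2$ satisfies
\[
\la(D)\le\Delta+C\log\Delta .
\]
A randomized algorithm finds such a decomposition in expected polynomial time.
\end{theorem}

\begin{corollary}[Undirected graphs]\label{cor:undirected}
A simple graph of maximum degree $\Delta\ge2$ can be decomposed into $\Delta/2+O(\log\Delta)$ linear forests in expected polynomial time.
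\end{corollary}

Theorem~\ref{thm:main} establishes the conjecture of Nakayama and P\'eroche up to an additive logarithmic term. We do not prove the exact conjecture, or a constant error term.

\subsection*{Overview of the Algorithm}
We view the arcs as the edges of a bipartite graph and keep a proper partial edge coloring with $q=\Delta+K$ colors, where $K=\Theta(\log\Delta)$. Every vertex then misses at least $K$ colors. The algorithm repeatedly finds a \defn{flaw} and applies a randomized \defn{repair}, which may create other flaws. As in entropy compression~\cite{moser,mt}, the process stops because undoing a repair takes less information than the repair used in random choices. This overview is informal.

\paragraph{Opening a cycle.}
Let $vy$ be an arc on a cycle of color $a$ and length $\ell$. Suppose that an in-neighbor $x$ of $y$ has no outgoing arc of color $a$. Moving the color $a$ from $vy$ to $xy$ attaches the cycle to the end of a path. Afterwards $a$ is one of only $O(K)$ colors missing at $v$, and $y$ can be recovered by walking back $\ell-1$ arcs from $v$. If a cycle is selected with probability proportional to $1/\ell$, the cost of naming $\ell$ is a harmonic sum. The repair therefore saves information once the load of $v$ exceeds a large multiple of $\log\Delta$.

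\paragraph{Randomizing the missing colors.}
We need $\Omega(K)$ choices for $x$. If too few neighbors of $y$ miss $a$, we pair $a$ with a color that many of them miss and run one phase of the randomization of~\cite{fm}. Among the colorings that this phase can produce, only an exponentially small fraction are as unbalanced as the original one. This saves $\Omega(K)$ bits.

\paragraph{Breaking ties.}
After the cycle is opened, $x$ and $y$ both miss the old color of $xy$. The count above works only if we separate them by a further random flip. This fails when $x$ and $y$ are the two ends of one alternating path, which is called a tie in~\cite{fm}. There a single tie is harmless, but here it is not. We make an edge with many ties a flaw of its own and repair it by rotating a random fan. The ties themselves record which fan was rotated.

\paragraph{Removing the dependence on $n$.}
An alternating path can reach far from its start, and its route changes as the algorithm runs. So there is no fixed dependency graph of small degree to which the local lemma could be applied. We show instead that it suffices to be able to undo each repair \emph{starting from any vertex that it touched}. Our repairs use color-disjoint paths, another device from~\cite{fm}. Such paths do not overwrite one another, so each can be followed back to the flaw with $O(\log\Delta)$ bits of advice.

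\subsection*{Related Work}
Table~\ref{tab:related} lists the general bounds. The closest results are those of Shi and Hu~\cite{shihu} and Christoph et al.~\cite{rotations}. The bounds of~\cite{lp,shihu} also hold for list colorings, which we do not treat. For a single color class, Christoph et al.~\cite{cyclefactors} showed that a uniformly random cycle factor of a $\Delta$-regular digraph has $O(n\log\Delta/\Delta)$ cycles in expectation. Theorem~\ref{thm:cycle} attains this density of cycles for a whole coloring, and does so locally at every vertex.

\begin{table}[t]
\centering\small
\begin{tabular}{lcl}
\toprule
\textbf{Reference} & \textbf{Error term} & \textbf{Applies to}\\
\midrule
Alon and Spencer~\cite{as} & $O(\Delta^{3/4}\log^{1/2}\Delta)$ & Digraphs and graphs\\
Ferber, Fox, and Jain~\cite{ffj} & $O(\Delta^{2/3-\varepsilon})$, some $\varepsilon>0$ & Graphs\\
Lang and Postle~\cite{lp} & $O(\sqrt\Delta\log^4\Delta)$ & Graphs\\
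Christoph et al.~\cite{rotations} & $O(\log n)$ & Graphs\\
Shi and Hu~\cite{shihu} & $O(\sqrt\Delta\log^4\Delta)$ & Digraphs and graphs\\
This paper & $O(\log\Delta)$ & Digraphs and graphs\\
\bottomrule
\end{tabular}
\caption{Linear forests used beyond $\Delta$ for digraphs, or beyond $\Delta/2$ for graphs.}
\label{tab:related}
\end{table}

Several other ingredients have earlier sources. Deleting a sparse transversal of the cycles with the local lemma is due to Alon~\cite{alon}. Fans are due to Vizing~\cite{vizing}. Cutting long alternating paths at random places appears in Duan, He, and Zhang~\cite{dhz}, and Bernshteyn and Dhawan~\cite{bd} analyzed chains of such paths by entropy compression. The language of flaws and the weighting of moves follow Achlioptas, Iliopoulos, and Sinclair~\cite{ai,ais}. Recording a history only up to the order of commuting steps is the idea behind Viennot's heaps of pieces~\cite{viennot}, and it also appears in Kolmogorov's work on the local lemma~\cite{kolmogorov}.

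\subsection*{Roadmap}
Section~\ref{sec:prelim} sets up the notation. Section~\ref{sec:blocks} describes the recoloring operations and proves the termination lemma. Section~\ref{sec:alg} gives the five repairs and proves the results stated above. Two routine proofs are in Appendix~\ref{sec:appendix}.

\section{Preliminaries}\label{sec:prelim}
Until Section~\ref{subsec:solve}, $D$ is a $\Delta$-regular digraph with $n$ vertices and $m$ arcs, and $\Delta$ exceeds a sufficiently large absolute constant. We use the parameters
\begin{gather*}
r:=\lceil30\log_2\Delta\rceil,\qquad K:=200r,\qquad R:=1000r,\qquad q:=\Delta+K,\\
L:=4rq^3,\qquad Q:=q^5,\qquad \Lambda:=2q^2 .
\end{gather*}
In particular, $q\le2\Delta$ and $r\ge30\ln q$. Every choice that is not said to be random is made by a fixed deterministic rule.

Let $B$ be the bipartite graph with two vertices $w^+,w^-$ for each vertex $w$ of $D$, and an edge $u^+w^-$ for each arc $uw$. It is simple and $\Delta$-regular. We write $N(y)$ for the neighborhood of $y$ in $B$. From now on a \defn{coloring} is a proper partial edge coloring $\chi:E(B)\to[q]\cup\{\bot\}$, where $\bot$ means uncolored. These are exactly the proper partial colorings of $D$. Let $U_\chi$ be the set of uncolored edges, and let $\miss_\chi(z)$ be the set of colors of $[q]$ that appear on no edge at $z$. Its size is $K$ plus the number of uncolored edges at $z$.

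For distinct $a,b\in[q]$, an \defn{$\{a,b\}$-component} is a component of the spanning subgraph of $B$ formed by the edges colored $a$ or $b$. It is an alternating cycle, an alternating path, or a single vertex. To \defn{flip} it is to exchange $a$ and $b$ on its edges. A flip keeps the coloring proper and does not change the $\{a,b\}$-components as subgraphs. If $z$ misses $a$, then its component is a path, possibly trivial, with $z$ as an end, and $z$ misses $b$ after this component is flipped.

We also join $w^+$ to $w^-$ by a \defn{link} with the permanent color $0$. Links are not edges of $B$. A directed cycle of $D$ with color $a$ and length $\ell$ corresponds to a cycle of length $2\ell$ that alternates between links and edges of color $a$.

The following two lemmas reduce Problem~\ref{prob:la} to Problem~\ref{prob:cycle}. They are proved in the appendix.

\begin{lemma}\label{lem:regular}
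Every $n$-vertex digraph of maximum degree $\Delta$ is contained in a $\Delta$-regular digraph on $(\Delta+1)n$ vertices, which can be built in polynomial time.
\end{lemma}

\begin{lemma}\label{lem:transversal}
Suppose that $\load_\chi(w)<R$ for all $w\in V(D)$. Then there is a set of arcs that contains an arc of every monochromatic directed cycle and has fewer than $20R$ arcs at each vertex. It can be found in expected polynomial time.
\end{lemma}

\section{Building Blocks and the Termination Lemma}\label{sec:blocks}

\subsection{Color-disjoint Operations}
Let $vy$ be an uncolored edge, and let $c\in\miss_\chi(v)$ and $c'\in\miss_\chi(y)$ be distinct. To \defn{insert $vy$ with $(c,c')$}, flip the $\{c,c'\}$-component of $v$ and then give $vy$ the color $c'$. This is the usual step in the proof of K\"onig's edge coloring theorem.

\begin{observation}\label{obs:insert}
Insertion keeps the coloring proper. Given $v$, $c$, and $c'$, it is undone by uncoloring the edge of color $c'$ at $v$ and then flipping the $\{c,c'\}$-component of $v$.
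\end{observation}
\begin{proof}
The component is a path starting at $v$. It enters every vertex on the other side of $B$ by an edge of color $c'$, so it avoids $y$. After the flip, both $v$ and $y$ miss $c'$. The second claim holds because a flip is its own inverse.
\end{proof}

An operation \defn{uses} a set $\Gamma$ of colors if it depends on and changes only the color classes in $\Gamma$, together with a designated edge that it may color. Operations are \defn{color-disjoint} if they use disjoint sets and their designated edges are distinct. Such operations change disjoint sets of edges. They can therefore be performed, and undone, in any order, and each acts as it would alone.

\subsection{Reversible Repairs}
The \defn{view} of a coloring at $z\in V(B)$ is its restriction to the edges at $z$.

\begin{definition}[Repair rule]
A \defn{repair rule} declares some colorings to be final. To every other coloring $\chi$ it assigns a \defn{root} in $V(B)$ and a finite probability distribution of \defn{outcomes}. Each outcome $o$ determines a new coloring $\chi'$ and a \defn{footprint} $S\subseteq V(B)$. We require that $|S|\le Q$, that $S$ contains the root, and that $S$ contains both ends of every edge on which $\chi$ and $\chi'$ differ. The pair $(\chi,o)$ is a \defn{move}, and its \defn{cost} is
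\[
\Pr[o]\cdot\Lambda^{|U_{\chi'}|-|U_\chi|}.
\]
\end{definition}

In our repairs, the outcome is simply the list of random choices made.

\begin{definition}[Decoder]
A \defn{decoder} is a deterministic procedure that knows $D$ and is given a start vertex in $V(B)$. Its only access to the coloring is to read, adaptively, the views of at most $Q$ vertices, each once. It \defn{reverses} a move \defn{from $z$} if, when started at $z$ on $\chi'$, it reads exactly the vertices of $S$, and it outputs $o$ and the views of $\chi$ at all vertices of $S$.

A \defn{family} is a finite set of decoders with nonnegative weights. It \defn{covers} a move \defn{from $z$} if some member reverses the move from $z$ and has weight at least the cost of the move.
\end{definition}

We will specify a family by an \defn{advice} string that is built into each decoder. Neither the set of advice strings nor their weights may depend on the coloring.

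\begin{lemma}[Termination]\label{lem:termination}
Suppose that a family of total weight at most $1/(16Q)$ covers every move of a repair rule from every vertex of its footprint. Start at any coloring and apply the rule until a final coloring is reached. The probability that at least $T$ moves are made is at most
\[
2^{2n}\bigl((q+1)\Lambda\bigr)^m\,2^{-T}.
\]
\end{lemma}

\begin{proof}
Fix the initial coloring $\chi_0$. An \emph{execution} is a possible sequence of $T$ moves, with colorings $\chi_1,\dots,\chi_T$ and footprints $S_1,\dots,S_T$. Move $i$ \emph{touches} the vertices of $S_i$. For $z\in S_i$, fix a member $A_{i,z}$ of the family that witnesses that move $i$ is covered from $z$.

\emph{Undoing an execution.} We store a view for every vertex, initially that of $\chi_T$, and mark all moves as pending. We maintain the following invariant for each vertex $z$. Among the moves touching $z$, the pending ones come first in time. The stored view at $z$ is that of $\chi_j$, where $j$ is the last pending move touching $z$, or $j=0$ if there is none.

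The procedure $\textsc{Undo}(z)$ is called only when some pending move touches $z$. Let $i$ be the last such move. The procedure runs $A_{i,z}$ from $z$. Whenever the decoder is about to read a vertex $z'$, it first calls $\textsc{Undo}(z')$ for as long as a pending move later than $i$ touches $z'$, and then supplies the stored view at $z'$. When the decoder finishes, the procedure stores the views that it outputs, and move $i$ ceases to be pending.

Move indices strictly increase along nested calls. Hence the recursion terminates and move $i$ stays pending throughout its own call. Suppose that all views supplied to $A_{i,z}$ so far are those of $\chi_i$. Then the next vertex $z'$ lies in $S_i$. After the nested calls, $i$ is the last pending move touching $z'$, so the view supplied is again that of $\chi_i$. By induction, the decoder reads all of $S_i$ and outputs the views of $\chi_{i-1}$ there. At that moment $i$ is the last pending move at every vertex of $S_i$, so the invariant is preserved.

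At the top level, go through the vertices $z$ in a fixed order, and call $\textsc{Undo}(z)$ for as long as a pending move touches $z$. Each move is undone exactly once.

\emph{Transcripts.} The \emph{transcript} of the execution consists of:
\begin{enumerate}[label=(\roman*),nosep]
\item the coloring $\chi_T$;
\item the ordered forest of the $T$ calls;
\item the nondecreasing sequence of start vertices of the top-level calls;
\item for each nested call, the index in $[Q]$ of the read of its parent that it precedes;
\item the decoder used by each call.
\end{enumerate}
The transcript suffices to replay the procedure, because the start vertex of a nested call is the vertex that its parent is about to read. The replay produces a list of footprints and outcomes. For each vertex, the moves touching it appear in this list in reverse chronological order.

Distinct executions have distinct transcripts. Indeed, suppose that two executions with the same transcript agree in their first $i-1$ moves. Then their $i$-th moves have the same root $v$. If $k$ of the first $i-1$ moves touch $v$, then in both executions move $i$ is the $(k+1)$-st move touching $v$. The list determines its outcome, so the $i$-th moves agree as well.

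\emph{Counting.} The powers of $\Lambda$ telescope, so the probability of an execution is $\Lambda^{|U_{\chi_0}|-|U_{\chi_T}|}$ times the product of the costs of its moves. This is at most $\Lambda^m$ times the product of the weights of the decoders in its transcript. Items (i)--(iv) have at most $(q+1)^m$, $4^T$, $\binom{2n+T}{T}\le2^{2n+T}$, and $Q^T$ possibilities, respectively. The product of the weights, summed over all possibilities for (v), is at most $(16Q)^{-T}$. Multiplying these bounds proves the lemma.
\end{proof}

\subsection{Finding the Root}
A \defn{segment} of a coloring is either a single edge of $B$, or a path of at most $L$ edges and links whose colors alternate between two values in $\{0,1,\dots,q\}$. Trivial paths are allowed. A move is \defn{shallow} if every vertex of its footprint $S$ is joined to the root by at most two consecutive segments of $\chi'$, all of whose vertices lie in $S$.

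\begin{lemma}\label{lem:root}
If a family of total weight $W$ covers a set of shallow moves from their roots, then a family of total weight at most $q^{12}W$ covers them from all vertices of their footprints.
\end{lemma}
\begin{proof}
A segment with a known first vertex is specified by the index of an edge there, or by an ordered pair of colors and a length. This gives at most $\Delta+(q+1)^2(L+1)\le q^6$ codes. Following a segment requires reading only its own vertices. For every decoder and every pair of codes, form a new decoder of the same weight. It follows the two segments and then runs the old decoder from the vertex reached, reusing any views that it has already read.
\end{proof}

\section{The Randomized Algorithm}\label{sec:alg}
Let $e$ be an edge of color $b$. A color $\beta\in[q]\setminus\{b\}$ is \defn{tied} to $e$ if the $\{b,\beta\}$-component containing $e$ is a cycle. The edge is \defn{rigid} if at least $q/2$ colors are tied to it. The \defn{test sets} of a vertex $y\in V(B)$ are
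\[
A(y,0):=\{z\in N(y):\chi(yz)\ne\bot\}
\]
and, for each rigid edge $e$ at $y$, with $b=\chi(e)$,
\[
A(y,b):=\{z\in N(y):\chi(yz)\text{ is tied to }e\}.
\]
There are five types of flaws.
\begin{enumerate}[label=\textbf{Type \arabic*:},leftmargin=*]
\item a path of $L$ edges in $B$ whose colors alternate between two colors of $[q]$.
\item a vertex of $B$ with at least $r$ uncolored edges.
\item a test set $A(y,b)$ and a color $\beta\in[q]\setminus\{b\}$ that is missing at fewer than $10r$ of its vertices.
\item a rigid edge.
\item a vertex of $D$ with load at least $R$.
\end{enumerate}
A coloring is final if it has no flaw. Otherwise we repair a flaw of the smallest type present, so each repair may assume that the earlier types are absent. We will use the following consequences.

\begin{observation}\label{obs:absent}
If there is no flaw of Type~1, then every $\{a,b\}$-component has at most $L$ vertices. If there is no flaw of Type~2, then $K\le|\miss_\chi(z)|\le2K$ for all $z$, and every test set has at least $q/2$ vertices.
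\end{observation}
\begin{proof}
Only the last claim needs an argument. We have $|A(y,0)|>\Delta-r\ge q/2$. Every color tied to an edge at $y$ appears at $y$, so $|A(y,b)|\ge q/2$ for $b\neq 0$.
\end{proof}

\subsection{Long Paths and Uncolored Edges}

\paragraph{Procedure Cut (Type 1).}
Let $P$ be the path, and let the root be its first vertex. Divide $P$ into $r$ consecutive blocks of $4q^3$ edges. Independently in each block, uncolor one uniformly random edge. The footprint is $V(P)$.

\begin{lemma}\label{lem:cut}
A family of total weight at most $q^62^{-r}$ covers all moves of Type~1 from all vertices of their footprints.
\end{lemma}
\begin{proof}
Each move has cost $(4q^3)^{-r}\Lambda^r=(2q)^{-r}$, which we take as the weight of each decoder. For a start vertex $z$, the advice gives the old colors of the first two edges of $P$ and the position of $z$ on $P$. For each block, it also gives the index of the newly uncolored edge among the edges at its end nearer to $z$ along $P$. There are at most $q^2(L+1)\Delta^r\le q^{r+6}$ advice strings.

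The decoder walks along $P$ from $z$ in both directions. The current position determines the old color $c$ of the next edge. If the current vertex still has an edge of color $c$, that is the next edge. Otherwise the next edge was uncolored, and the advice identifies it. This recovers $P$, its old colors, and the outcome.
\end{proof}

\paragraph{Procedure Fill (Type 2).}
Let the root $v$ have uncolored edges $vy_1,\dots,vy_r$. Since $K\ge2r$, we can choose $2r$ distinct colors $c_i\in\miss_\chi(v)$ and $c_i'\in\miss_\chi(y_i)$. Insert each $vy_i$ with $(c_i,c_i')$. These insertions are color-disjoint. The footprint consists of the vertices $y_i$ and the vertices of the $r$ flipped components.

\begin{lemma}\label{lem:fill}
Moves of Type~2 are shallow, and a family of total weight at most $2^{-r}$ covers them from their roots.
\end{lemma}
\begin{proof}
Each footprint vertex is joined to $v$ by one segment. The move is deterministic and colors $r$ edges, so its cost is $\Lambda^{-r}$. The advice lists the $2r$ colors, and the decoder applies Observation~\ref{obs:insert} to each pair. The total weight is at most $q^{2r}\Lambda^{-r}=2^{-r}$.
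\end{proof}

\subsection{Randomizing Missing Colors}
Let $A=A(y,b)$ and $\beta$ form a flaw of Type~3. Each vertex of $A$ misses at least $K-2$ colors other than $b$ and $\beta$. Since $|A|\ge q/2$, some color $\gamma\in[q]\setminus\{b,\beta\}$ is missing at $(K-2)/2=100r-1$ or more vertices of $A$. Define
\[
X:=\{z\in A:\ \chi(yz)\notin\{\beta,\gamma\}\text{ and }z\text{ misses exactly one of }\beta,\gamma\}.
\]
Then $|X|\ge(100r-1)-10r-2\ge80r$. Every vertex of $X$ is an end of a nontrivial path that is a $\{\beta,\gamma\}$-component. As in~\cite{fm}, it shares this path with at most one other vertex of $X$. So $X$ meets at least $40r$ distinct paths.

\paragraph{Procedure Spread (Type 3).}
The root is $y$. For $i=1,\dots,40r$, let $x_i$ be the first vertex of $X$, in a fixed order of $V(B)$, that lies on none of $P_1,\dots,P_{i-1}$, and let $P_i$ be its $\{\beta,\gamma\}$-component. Flip each $P_i$ independently with probability $1/2$. The footprint consists of $y$, $N(y)$, and the vertices of the paths $P_i$. If $b\ne0$, it also includes the vertices of the $\{b,c\}$-component of $y$ for every $c\in[q]\setminus\{b,\beta,\gamma\}$.

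\begin{lemma}\label{lem:spread}
Moves of Type~3 are shallow, and a family of total weight at most $q^42^{-r}$ covers them from their roots.
\end{lemma}
\begin{proof}
A vertex of $P_i$ reaches $y$ along $P_i$ and the edge $x_iy$. Every other footprint vertex reaches $y$ by one segment.

We claim that $X$ can be computed from $b,\beta,\gamma$ and the views of $\chi'$ on the footprint. The flips preserve the set of edges with a color in $\{\beta,\gamma\}$, and they change no other edge. Hence they preserve both conditions in the definition of $X$ that mention $\beta$ and $\gamma$. Now let $yz$ have a color $c\notin\{\beta,\gamma\}$. If $b=0$, then $z\in A$. If $b\ne0$, then $z\in A$ exactly when $c\neq b$ and the $\{b,c\}$-component of $y$ is a cycle, and this component is unchanged. This proves the claim. The $\{\beta,\gamma\}$-components are unchanged as subgraphs, so the decoder can then compute all $x_i$ and $P_i$.

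The advice consists of $b,\beta,\gamma$ and the set $I:=\{i:\beta\in\miss_\chi(x_i)\}$. Comparing $I$ with the views of $\chi'$ shows which paths were flipped, so the decoder reverses the move. The cost is $2^{-40r}$, which we take as the weight. Because of the flaw, $|I|<10r$. By Hoeffding's inequality, the total weight is at most
\[
(q+1)q^2\cdot\Pr\bigl[\operatorname{Bin}(40r,\tfrac12)<10r\bigr]\le(q+1)q^2e^{-5r}\le q^42^{-r}.\qedhere
\]
\end{proof}

\subsection{Breaking Ties with a Random Fan}
Let $xy$ be a rigid edge of color $b$, and let $A=A(y,b)$. There is no flaw of Type~3, so every color other than $b$ is missing at $10r$ or more vertices of $A$.

\paragraph{Procedure Untie (Type 4).}
The root is $y$. Fix $z_0\in A$ and put $\beta_0:=\chi(yz_0)$. For $i=1,\dots,r$, choose $z_i$ uniformly among the vertices of $A\setminus\{z_0,\dots,z_{i-1}\}$ that miss $\beta_{i-1}$ in $\chi$, and put $\beta_i:=\chi(yz_i)$. There are at least $9r$ choices each time. Then uncolor $yz_0$, and recolor $yz_i$ with $\beta_{i-1}$ for $i=1,\dots,r$. The result is proper, since the $\beta_i$ are distinct and $z_i$ missed $\beta_{i-1}$.

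By the definition of $A$, the edge $xy$ lies on a $\{b,\beta_i\}$-alternating cycle $C_i$ of $\chi$ for each $0\le i\le r$. The footprint is $\bigcup_iV(C_i)$.

\begin{lemma}\label{lem:untie}
Moves of Type~4 are shallow, and a family of total weight at most $2q^42^{-r}$ covers them from their roots.
\end{lemma}
\begin{proof}
The path $P_i:=C_i-y$ runs from $x$ to $z_i$. Its first edge has color $\beta_i$ and its last edge has color $b$. Only edges at $y$ change, so $P_i$ keeps its colors. Each of its vertices thus reaches $y$ along $P_i$ and the edge $xy$, and the move is shallow.

In $\chi'$, the vertex $z_i$ misses $\beta_i$. So if we start at $x$ and follow the colors $\beta_i,b,\beta_i,\dots$ for as long as possible, we trace exactly $P_i$ and stop at $z_i$. Thus $\beta_i$ determines $z_i$. For $i\ge1$, the vertex $z_i$ in turn determines $\beta_{i-1}=\chi'(yz_i)$.

The advice is the pair $(b,\beta_r)$. The decoder finds $x$ through the edge of color $b$ at $y$, and then recovers $z_r,\beta_{r-1},z_{r-1},\dots,\beta_0,z_0$ in turn. This reverses the move. One edge became uncolored, so the cost is at most $(9r)^{-r}\Lambda\le2q^22^{-r}$. We give this weight to each of the at most $q^2$ decoders.
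\end{proof}

\subsection{Opening Cycles}
Let $w$ be a vertex of $D$ with $\load_\chi(w)\ge R$, and let $v:=w^+$. Call a color $a$ \defn{cyclic} if $w$ lies on a directed cycle of color $a$ and length at most $q$. This cycle is unique, and we write $\ell_a$ for its length. Thus $\sum_{a\text{ cyclic}}1/\ell_a\ge R$.

\paragraph{Procedure Open (Type 5).}
The root is $v$. We first make $r$ rounds of choices, all with reference to $\chi$. Each round selects five colors. A color is \defn{fresh} if it has not been selected before, in this round or an earlier one. At most $5r$ colors are ever selected. One round proceeds as follows.
\begin{enumerate}[label=(\arabic*)]
\item Select a fresh cyclic color $a$ with probability proportional to $1/\ell_a$. The normalizing sum is at least $R-5r\ge R/2$. Let $vy$ be the edge of color $a$ at $v$.
\item Choose $x$ uniformly among the vertices of $A(y,0)$ that miss $a$ and for which $\chi(xy)$ is fresh, and select $b:=\chi(xy)$. There is no flaw of Type~3, so there are at least $10r-5r=K/40$ choices.
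\item Select $b'$ uniformly among the fresh colors not tied to $xy$. There is no flaw of Type~4, so there are at least $q/2-5r\ge q/4$ choices.
\item Select a uniformly random fresh $c\in\miss_\chi(v)$, and then a uniformly random fresh $c'\in\miss_\chi(y)$. There are at least $K-5r\ge K/2$ choices for each.
\end{enumerate}
Then, for each round, perform the following operation.
\begin{enumerate}[label=(\roman*)]
\item Uncolor $vy$ and recolor $xy$ with $a$.
\item Flip the $\{b,b'\}$-component of $x$.
\item Insert $vy$ with $(c,c')$.
\end{enumerate}
Step~(i) keeps the coloring proper because $x$ misses $a$. The operation of a round uses only its five colors, so the $r$ operations are color-disjoint. The set of uncolored edges does not change. The footprint consists of the vertices of the $2r$ flipped components, together with both copies of every vertex on the $r$ selected cycles.

\begin{lemma}\label{lem:after-open}
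For each round, $a\in\miss_{\chi'}(v)$, $b\in\miss_{\chi'}(y)$, and $b'\in\miss_{\chi'}(x)$. Moreover, the walk in $\chi'$ that starts at $v$ and follows the colors $0,a,0,a,\dots$ reaches $y$ after $2\ell_a-1$ steps and $x$ after $2\ell_a$ steps.
\end{lemma}
\begin{proof}
After step~(i), $v$ misses $a$, and both $x$ and $y$ miss $b$. If $y$ were now in the $\{b,b'\}$-component of $x$, then $x$ and $y$ would be its two ends. Together with $xy$, it would form a $\{b,b'\}$-alternating cycle of $\chi$, although $b'$ is not tied to $xy$. So after step~(ii), $x$ misses $b'$ and $y$ still misses $b$. Step~(iii) and the other rounds do not involve $a$, $b$, or $b'$.

The only change to color class $a$ is that $xy$ replaces $vy$. Hence the walk runs backwards around the old cycle, through $\ell_a$ links and $\ell_a-1$ edges, until it reaches $y$. It then takes the edge $yx$.
\end{proof}

\begin{lemma}\label{lem:open}
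Moves of Type~5 are shallow, and a family of total weight at most $2^{-r}$ covers them from their roots.
\end{lemma}
\begin{proof}
The walk of Lemma~\ref{lem:after-open} is a segment, as $2\ell_a\le2q\le L$. Its vertices are $x$ and both copies of the vertices of the old cycle. A vertex of the component flipped in~(ii) reaches $x$ by one segment and then $v$ by this walk. A vertex of the component flipped in~(iii) reaches $v$ by one segment. So the move is shallow.

Given the earlier rounds, any particular choices in a round with $\ell_a=\ell$ have probability at most
\[
p(\ell):=\frac{2}{R\ell}\cdot\frac{40}{K}\cdot\frac4q\cdot\frac{4}{K^2}=\frac{1280}{R\,\ell\,qK^3}.
\]
The number of uncolored edges is unchanged, so the cost of the move is at most the product of these bounds over the rounds.

For each round, in order, the advice gives
\begin{itemize}[nosep]
\item the length $\ell=\ell_a\in\{2,\dots,q\}$ and the color $c\in[q]$;
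\item the positions of $a$, $b$, and $b'$ in the sorted sets $\miss_{\chi'}(v)$, $\miss_{\chi'}(y)$, and $\miss_{\chi'}(x)$.
\end{itemize}
Each position lies in $[2K]$, by Observation~\ref{obs:absent} and because $U_{\chi'}=U_\chi$. The weight of a decoder is the product of $p(\ell)$ over the $r$ lengths in its advice.

For each round, the decoder obtains $a$ from the view at $v$. It follows the walk of Lemma~\ref{lem:after-open} to find $y$ and $x$, obtains $b$ and $b'$ from their views, and reads $c'=\chi'(vy)$. It now knows the outcome. It undoes step~(iii) by Observation~\ref{obs:insert}, flips the $\{b,b'\}$-component of $x$, and restores the colors of $xy$ and $vy$ to $b$ and $a$. In doing so it reads exactly the footprint.

Summing over the advice for a single round gives at most
\[
(2K)^3\,q\sum_{\ell=2}^{q}p(\ell)\le\frac{10240\ln q}{R}\le\frac12,
\]
since $R=1000r\ge30000\ln q$. The total weight is at most the $r$-th power of this sum.
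\end{proof}

\subsection{Complete Algorithm and its Analysis}
Algorithm~\ref{alg:main} combines the five procedures.

\begin{algorithm}[H]
\caption{Randomized cycle reduction}\label{alg:main}
\begin{algorithmic}[1]
\STATE \textbf{Input:} a $\Delta$-regular digraph $D$
\STATE \textbf{Output:} a coloring with no flaw
\STATE build $B$ and let $\chi$ leave every edge uncolored
\WHILE{$\chi$ has a flaw}
\STATE take the first flaw of the smallest type present
\STATE apply \textsc{Cut}, \textsc{Fill}, \textsc{Spread}, \textsc{Untie}, or \textsc{Open}, according to its type
\ENDWHILE
\STATE \textbf{return} $\chi$
\end{algorithmic}
\end{algorithm}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:cycle}}]
Each footprint contains its root and both ends of all changed edges. By Observation~\ref{obs:absent}, it has at most $2qL\le Q$ vertices. So the five procedures define a repair rule.

\emph{Bounding the number of moves.} Apply Lemma~\ref{lem:root} to the families of Lemmas~\ref{lem:fill}, \ref{lem:spread}, \ref{lem:untie}, and~\ref{lem:open}, and add the family of Lemma~\ref{lem:cut}. The resulting family covers every move from every vertex of its footprint. Its total weight is at most
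\[
\bigl(q^6+q^{12}(2+3q^4)\bigr)2^{-r}\le q^{17}\Delta^{-30}\le\frac1{16Q}.
\]
By Lemma~\ref{lem:termination}, the algorithm stops with probability one, after $O(n+m\log q)=O(m\log\Delta)$ moves in expectation.

\emph{Bounding the time.} All flaws can be found by computing the components for each of the $O(q^2)$ pairs of colors, together with the monochromatic cycles. This takes polynomial time, as does each repair.

\emph{Correctness.} The output is a proper partial coloring with $\Delta+200r$ colors. It has no flaw of Type~5, so all loads are less than $1000r$. It has no flaw of Type~2, so each of $w^+$ and $w^-$ meets fewer than $r$ uncolored edges, for every $w\in V(D)$.
\end{proof}

\subsection{Solving Problem~\ref{prob:la}}\label{subsec:solve}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}}]
If every vertex meets at most $d$ arcs of a given set, then the greedy algorithm partitions that set into at most $2d$ matchings. Every matching is a directed linear forest. This proves the theorem for bounded $\Delta$, once $C$ is large enough.

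For large $\Delta$, Lemma~\ref{lem:regular} lets us assume that $D$ is $\Delta$-regular, because a subdigraph of a directed linear forest is again one. Take the coloring of Theorem~\ref{thm:cycle} and uncolor the arcs given by Lemma~\ref{lem:transversal}. Each color class now has in-degrees and out-degrees at most one and contains no directed cycle. It is therefore a directed linear forest. Every vertex meets fewer than $2r+20R$ uncolored arcs, and we partition these into matchings greedily. The number of forests is at most
\[
\Delta+200r+2(2r+20R)=\Delta+O(\log\Delta).
\]
Every step runs in expected polynomial time.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:undirected}}]
Join a new vertex to all vertices of odd degree, orient each component along an Euler tour, and delete the new vertex. The resulting orientation has in-degrees and out-degrees at most $\lceil\Delta/2\rceil$. Apply Theorem~\ref{thm:main}, or the greedy bound if these degrees are at most one, and forget the directions.
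\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ai} D. Achlioptas and F. Iliopoulos. Random walks that find perfect objects and the Lov\'asz local lemma. \emph{J. ACM}, 63(3), 2016.
\bibitem{ais} D. Achlioptas, F. Iliopoulos, and A. Sinclair. Beyond the Lov\'asz local lemma: point to set correlations and their algorithmic applications. In \emph{FOCS}, 2019.
\bibitem{aeh} J. Akiyama, G. Exoo, and F. Harary. Covering and packing in graphs III: cyclic and acyclic invariants. \emph{Math. Slovaca}, 30:405--417, 1980.
\bibitem{alon} N. Alon. The linear arboricity of graphs. \emph{Israel J. Math.}, 62:311--325, 1988.
\bibitem{as} N. Alon and J. H. Spencer. \emph{The Probabilistic Method}. Wiley, fourth edition, 2016.
\bibitem{bd} A. Bernshteyn and A. Dhawan. A linear-time algorithm for $(1+\epsilon)\Delta$-edge-coloring. arXiv:2407.04887, 2024.
\bibitem{cyclefactors} M. Christoph, N. Dragani\'c, A. Gir\~ao, E. Hurley, L. Michel, and A. M\"uyesser. Cycle-factors of regular graphs via entropy. arXiv:2507.19417, 2025.
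\bibitem{rotations} M. Christoph, N. Dragani\'c, A. Gir\~ao, E. Hurley, L. Michel, and A. M\"uyesser. New bounds for linear arboricity and related problems. arXiv:2507.20500, 2025.
\bibitem{dhz} R. Duan, H. He, and T. Zhang. Dynamic edge coloring with improved approximation. In \emph{SODA}, 2019.
\bibitem{ffj} A. Ferber, J. Fox, and V. Jain. Towards the linear arboricity conjecture. \emph{J. Combin. Theory Ser. B}, 142:56--79, 2020.
\bibitem{fm} J. T. Fineman and S. A. Mohammadi. More efficient parallel $(\Delta+1)$-edge coloring. arXiv:2609.35693, 2026.
\bibitem{hlbs} W. He, H. Li, Y. Bai, and Q. Sun. Linear arboricity of regular digraphs. \emph{Acta Math. Sin. (Engl. Ser.)}, 33:501--508, 2017.
\bibitem{kolmogorov} V. Kolmogorov. Commutativity in the algorithmic Lov\'asz local lemma. \emph{SIAM J. Comput.}, 47(6), 2018.
\bibitem{lp} R. Lang and L. Postle. An improved bound for the linear arboricity conjecture. \emph{Combinatorica}, 43:547--569, 2023.
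\bibitem{moser} R. A. Moser. A constructive proof of the Lov\'asz local lemma. In \emph{STOC}, 2009.
\bibitem{mt} R. A. Moser and G. Tardos. A constructive proof of the general Lov\'asz local lemma. \emph{J. ACM}, 57(2), 2010.
\bibitem{np} A. Nakayama and B. P\'eroche. Linear arboricity of digraphs. \emph{Networks}, 17:39--53, 1987.
\bibitem{shihu} Y. Shi and P. Hu. The list linear arboricity of digraphs. arXiv:2512.20195, 2025.
\bibitem{viennot} G. X. Viennot. Heaps of pieces, I: basic definitions and combinatorial lemmas. In \emph{Combinatoire \'enum\'erative}, Lecture Notes in Math. 1234, Springer, 1986.
\bibitem{vizing} V. G. Vizing. On an estimate of the chromatic class of a $p$-graph. \emph{Diskret. Analiz}, 3:25--30, 1964.
\end{thebibliography}

\appendix
\section{Additional Details}\label{sec:appendix}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:regular}}]
Give each vertex $w$ a total of $\Delta-d^+(w)$ out-stubs and $\Delta-d^-(w)$ in-stubs. There are equally many stubs of each kind, so we can pair the out-stubs with the in-stubs. Let $j(u,w)\le\Delta$ be the number of out-stubs of $u$ paired with in-stubs of $w$, where $u=w$ is allowed.

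Take $\Delta+1$ disjoint copies of the digraph, indexed by $\mathbb Z_{\Delta+1}$. For all $u,w$, all $i\in\mathbb Z_{\Delta+1}$, and all $s\in\{1,\dots,j(u,w)\}$, add an arc from $u$ in copy $i$ to $w$ in copy $i+s$. The new arcs are distinct and join different copies, so they create no loops or parallel arcs. All in-degrees and out-degrees become $\Delta$.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:transversal}}]
We use two standard results. The first is the Chernoff bound: if $Y$ is a sum of independent indicator variables and $t\ge6\,\mathbb E[Y]$, then $\Pr[Y\ge t]\le2^{-t}$. The second is the theorem of Moser and Tardos~\cite{mt}. Suppose that each of $n$ events is determined by some of a collection of independent variables, has probability at most $p$, and shares variables with at most $d$ other events, where $d\ge1$. If $ep(d+1)\le1$, then an assignment avoiding all the events is found after an expected $O(n)$ resamplings.

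For each monochromatic directed cycle $C$, fix $\min\{|C|,q\}$ of its arcs as candidates. Pick one candidate uniformly at random, independently for different cycles. Let $Y_w$ be the number of picked arcs at $w$. At most $q$ cycles pass through $w$, and each has two arcs there. So $Y_w$ is a sum of independent indicators with
\[
\mathbb E[Y_w]\le2\load_\chi(w)+q\cdot\frac2q\le2R+2 .
\]
Hence $\Pr[Y_w\ge20R]\le2^{-20R}$.

This event is determined by the at most $q$ cycles that have a candidate at $w$, and the candidates of one cycle meet at most $2q$ vertices. It therefore shares variables with at most $2q^2$ other such events. Since $e\,2^{-20R}(2q^2+1)\le1$, the theorem of Moser and Tardos gives a choice with $Y_w<20R$ for every $w$.
\end{proof}

\end{document}
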